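\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\Psm}{\P_{\mathrm{sm}}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tP}{\tilde\Phi}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Airy line ensemble at the last paths]{Airy line ensemble at the last paths between rough and smooth, for all weights}
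\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the last paths of $a$-dimers at the rough-smooth boundary of the two-periodic Aztec diamond of size $n$ converge to the Airy line ensemble, uniformly on compact sets, whenever $na(1-a)^2\to\infty$. For fixed $a\in(0,1)$ this settles a conjecture of Beffara, Chhita and Johansson. The weight may also tend to $0$ or to $1$, and the condition on the rate is optimal.
\end{abstract}
\maketitle

\section{Introduction}
In the two-periodic Aztec diamond \cite{CY,CJ} each edge has weight $a<1$ or weight $1$. A large sample has a smooth region in the middle, surrounded by a rough region and four frozen corners. Beffara, Chhita and Johansson \cite{BCJ2} grouped the dimers of weight $a$ into loops and long paths, which are level lines of the height function. They conjectured that, for every $a\in(0,1)$, the last path before the smooth region converges to the Airy process.

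Three earlier results are closest to this question. In \cite{BCJ2}, which builds on \cite{BCJ1}, signed counts of the paths are shown to converge to the extended Airy kernel point process if $a<1/3$. Johansson and Mason \cite{JM} obtained the finite dimensional distributions of the last path for $a=n^{-1+\gamma}$ with $\gamma>0$ small enough (below $1/2$). In that regime a given line is unlikely to meet even one dimer pointing backwards. For fixed $a$, Chhita, Dauvergne and Finn \cite{CDF} found the limit of the height function, and proved finite dimensional convergence to the Airy line ensemble for a different family of curves, the backbone paths of a Temperleyan forest. They leave the paths of $a$-dimers open, and explain that the available counting arguments do not reach the whole range of $a$.

Here we prove the conjecture in a stronger form. Theorem \ref{main} treats all of the last paths jointly and gives uniform convergence, overhangs included. It allows any sequence $a=a_n$ with $na(1-a)^2\to\infty$. This is the whole range between the discrete Bessel regime $a\asymp1/n$ of \cite{JM} and the regime $1-a\asymp n^{-1/2}$ of \cite{Bain}. Like the papers above, we work at the point where the boundary meets the diagonal.

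The difficulty is to exclude thin protrusions of a path, which averages of the height function do not detect. We reweight the model along a polylogarithmic number of lines. In the limit this conditions the Airy curves to avoid a rectangle. The new measure is still a dimer measure, and inside the rectangle its inverse Kasteleyn matrix is extremely close to that of the smooth phase. The smooth phase is a subcritical double random current, which has no long level lines.

The link between dimers, two Ising models and random currents is due to \cite{Dub,BdT,DL}. The splitting of a Laplace transform into a smooth factor and an Airy factor goes back to \cite{BCJ1}, and local comparisons with the smooth phase are used in \cite{BCJ2,CDF}. Other borrowed ideas are credited where they occur.

Section \ref{sDef} states the theorem and deduces it from six propositions. Section \ref{sForm} gives a formula for the kernel, and Section \ref{sAs} its asymptotics. The reweighted measures are studied in Section \ref{sTilt}. Section \ref{sIsing} contains the estimates that come from the Ising model, and Section \ref{sFence} transfers them to the Aztec diamond. Section \ref{sBack} determines which path follows which Airy curve. Section \ref{sCentre} finds the index of the last path when $a\to0$.

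\section{Definitions and results}\label{sDef}
\subsection{Definition of the model}
Let $n=4m$. The graph $AD$ has as vertices the points of $\{0,\dots,2n\}^2$ with odd coordinate sum. Those with odd first coordinate are white and the others are black. Edges join vertices that differ by $\pm\vec e_1=\pm(1,1)$ or $\pm\vec e_2=\pm(-1,1)$. A lattice square whose centre $(i,j)$ has odd coordinates is an $a$-face if $i+j\equiv2\pmod4$, and a $b$-face otherwise. Edges of $a$-faces have weight $a\in(0,1)$ and edges of $b$-faces have weight $1$. The measure $\P$ gives each perfect matching a probability proportional to the product of its weights. Put
\[
c=\frac a{1+a^2},\quad v=\sqrt{1-2c},\quad p=\Big(\frac{mc(1+c)}{2v}\Big)^{1/3},\quad q=\frac{2vp^2}c,\quad L=\frac1v,\quad N=pv .
\]
Then
\begin{equation}\label{scales}
N^3\asymp na(1-a)^2,\qquad qv=2N^2/c,\qquad mv=Nq/(1+c).
\end{equation}
We assume throughout that $N\to\infty$. Constants $C$ may depend on other fixed parameters, but never on $n$ or $a$.

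\subsection{The Airy line ensemble}
Let $\Ai_t(x)=e^{tx+2t^3/3}\Ai(x+t^2)$ and $g_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$. The parabolic Airy line ensemble \cite{PS,CH} is the sequence of continuous random functions $\cA_1>\cA_2>\cdots$ whose values at finitely many times form a determinantal process with kernel
\begin{equation}\label{airy}
\int_0^\infty\Ai_t(x+u)\Ai_{-s}(y+u)\,du-\ind_{t>s}\,g_{t-s}(x-y).
\end{equation}
The Airy process is $\cA_1(t)+t^2$. We write $\mathfrak a_t(x)=\#\{i:\cA_i(t)>x\}$. \emph{Gap $i$} is the open set between the graphs of $\cA_{i+1}$ and $\cA_i$, where $\cA_0=\infty$.

\subsection{Geometric definitions}
Consider the lattice squares with centres in $[-1,2n+1]^2$. From now on an $a$-face is called a \emph{face}, a $b$-face is called a \emph{block}, and a square whose centre has even coordinates is called a \emph{bond}. Each bond has two $a$-edges and two $b$-edges, where edges outside $AD$ count as empty. It joins two blocks and separates two faces. Blocks and bonds are the vertices and edges of the squished graph of \cite{BCJ2}. A \emph{$*$-path} is a sequence of faces in which consecutive ones touch a common block.

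Let $h$ be one quarter of the usual height function, restricted to faces and blocks. We recall its six-vertex description \cite{EKLP}. It is an integer on faces, and $|h(u)-h(f)|=\frac12$ if the block $u$ touches the face $f$. Its boundary values are $h(i,-1)=h(-1,i)=(i+1)/4$, extended by the rotation by $\pi$. The two faces of a bond have different heights exactly when the bond carries a single $a$-dimer. Such a bond is called \emph{odd}. The two blocks of a bond have different heights exactly when it carries a single $b$-dimer. Every function with these boundary values and increments occurs, and it determines the matching up to rotating the pairs of dimers that share a bond.

Let $b_*=\sqrt{1+a^2}$. Dividing all edge weights by $b_*$, we get
\begin{equation}\label{six}
\P(h)\propto(a/b_*)^{\#\{\text{odd bonds}\}}\,(1/b_*)^{\#\{\text{bonds }uu'\,:\,h(u)\ne h(u')\}}.
\end{equation}
This law is invariant under the rotation by $\pi$ and under the reflection in the main diagonal.

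With the mirror convention of \cite{BCJ2}, the odd bonds split into loops and paths which do not cross. For $0\le j<2m$ there are two paths of \emph{level} $j+\frac12$, and they pair up the four boundary blocks of that height. The path $\Gamma^b_j$ starts on the bottom side and $\Gamma_j^t$ on the top side. One of them ends on the left side and the other on the right. Each is bordered by a $*$-path of height $j$ and a $*$-path of height $j+1$.

\subsection{Coordinates and the main theorem}
For $t,x\in\Z$, the face $(t,x)$ is the one centred at $(n+1+2x)\vec e_1+2t\vec e_2$. The faces with a given $t$ form a \emph{column}. The rescaled coordinates are
\[
\hat t=t/q,\qquad\hat x=(x+mv)/p .
\]
A fixed rescaled time $t$ always refers to column $\lfloor qt\rfloor$. A path has a \emph{crossing} at $(t,x)$ if it uses the bond between $(t,x-1)$ and $(t,x)$. The lower left half of the diamond is $\{x\le0\}$.

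Let $H$ be the number of paths $\Gamma_j^b$ that end on the left side. The last path is then $\Gamma^b_{H-1}$. For $t\in\R$, let $\Gamma_i(t)$ be the largest $\hat x$ such that $x\le0$ and $\Gamma^b_{H-i}$ has a crossing at $(\lfloor qt\rfloor,x)$. If there is none, let $\Gamma_i(t)=-\infty$.

\begin{theorem}\label{main}
Let $a=a_n\in(0,1)$ satisfy $na(1-a)^2\to\infty$. The Aztec diamonds can be coupled with $\cA$ so that, for all $i\ge1$ and $D,\eps>0$, the following hold with probability tending to one.
\begin{enumerate}
\item $\sup_{|t|\le D}|\Gamma_i(t)-\cA_i(t)|<\eps$.
\item Every crossing of $\Gamma^b_{H-i}$ with $|\hat t|\le D$, $\hat x\ge-D$ and $x\le0$ satisfies $|\hat x-\cA_i(\hat t)|<\eps$.
\item If $a\to0$, then $H=m$.
\end{enumerate}
\end{theorem}

When $a\to0$ we have $2p\sim(an)^{1/3}$ and $2q\sim(n^2/a)^{1/3}$, so (1) and (3) contain the main theorem of \cite{JM}. For fixed $a$ one has to allow a random index, because the height of the smooth region remains random \cite{BN,CDF}.

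\begin{remark}
The hypothesis is necessary for (1). Suppose that $N$ is bounded along a subsequence. If $a\le\frac12$, then $p$ is bounded, so $\Gamma_1(0)$ lies in a lattice whose mesh does not shrink. If $a\ge\frac12$, then $\Gamma_1(0)\le mv/p\le CN^2$. Either property prevents convergence to the Tracy--Widom law.
\end{remark}

\subsection{Fences and events of high probability}
Given $h$, we define a set $\omega$ of \emph{open} bonds as in \cite{DL}. Odd bonds are open. Bonds whose two blocks have different heights are closed. Every other bond is closed with probability $1/b_*$, independently.

A \emph{cluster} is a component of blocks joined by open bonds. A \emph{sea} is a component of faces, where two faces are adjacent if a closed bond separates them. The height is constant on each cluster and on each sea. A \emph{fence} is a cycle in a sea. Paths lie in clusters, so they cannot cross a fence.

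Intervals will be closed, with distinct dyadic endpoints. For such an interval $I$ and dyadic $t$, let $\bar h_t(I)$ be the average over $\hat x\in I$ of the step function $h(\lfloor qt\rfloor,\lfloor x\rfloor)$. Let $\bar{\mathfrak a}_t(I)$ be the average of $\mathfrak a_t$ over $I$.

\begin{proposition}\label{pLin}
Jointly in $t,I,I'$, the variables $\bar h_t(I)-\bar h_t(I')$ converge in law to $\bar{\mathfrak a}_t(I')-\bar{\mathfrak a}_t(I)$.
\end{proposition}

This is proved in Section \ref{sTilt}. By Skorokhod's theorem we may assume that the convergence is almost sure, and this is the coupling in Theorem \ref{main}. An event holds \emph{whp on $\cV$} if the probability that $\cV$ holds and the event fails tends to zero. A countable family of such statements may be applied to any finite subfamily chosen as a function of $\cA$.

A \emph{rectangle} is a set $S=[t_1,t_2]\times[x_1,x_2]$ with dyadic $t_1\le t_2$ and $x_1<x_2$, in rescaled coordinates. We allow $x_2=\infty$. On the lattice this is read as $x_2=mv/p+1$, just beyond the centre of the diamond. We call $S$ \emph{vacant} if it meets no graph of an $\cA_i$. Let $S_n$ be the set of blocks within one lattice step of $S$. A fence \emph{around $S$} is one that surrounds $S_n$. The smooth phase $\Psm$ is defined in Section \ref{sIsing}.

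\begin{proposition}\label{pFence}
Let $S$ be a rectangle and $\delta>0$. Whp on the event that $S$ is vacant, there is a fence around $S$ within rescaled distance $\delta$ of $S$. Moreover, let $\mathbf d$ be the vector of increments of $h$ along the part of a given column that lies in $S$. Then, uniformly over sets $\Xi$,
\begin{equation}\label{indep}
\P(\mathbf d\in\Xi,\ S\text{ vacant})=\Psm(\mathbf d\in\Xi)\,\P(S\text{ vacant})+o(1).
\end{equation}
\end{proposition}

\begin{proposition}\label{pHole}
For each rectangle $S$, whp every fence around $S$ lies in a sea that contains a boundary face.
\end{proposition}

These are proved in Sections \ref{sFence} and \ref{sIsing}. Two fences around a common block either meet or are nested. If both are joined to the boundary, they therefore lie in the same sea. Any two rectangles in a gap are linked by a chain of overlapping rectangles in that gap. Hence, whp, the fences around rectangles in gap $i$ belong to a single sea $Z_i$. Let $H_i$ be its height.

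\begin{proposition}\label{pLevel}
Let $t$ and $x_1<x_2$ be dyadic.
\begin{enumerate}
\item On the event that $\{t\}\times I$ lies in gap $i$, we have $\bar h_t(I)-H_i\to0$ in probability. Consequently $H_i=H_0-i$ whp.
\item Whp, every path with a crossing in $\{t\}\times[x_1,x_2]$ has level between $H_0-\mathfrak a_t(x_1)$ and $H_0-\mathfrak a_t(x_2)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{pCorner}
For each $i\ge1$, whp no $*$-path in $\{h<H_0\}$ joins $Z_i$ to the upper right corner.
\end{proposition}

\begin{proposition}\label{pCentre}
If $a\to0$, then $H_0=m$ whp.
\end{proposition}

The first two are proved in Section \ref{sBack} and the third in Section \ref{sCentre}.

\begin{proof}[Proof of Theorem \ref{main}]
All statements hold whp. Take $D$ dyadic. Choose $k\ge i$ and a dyadic $D'$, depending on $\cA$, so that $\cA_k<-D-1$ and $\cA_{k+1}>1-D'$ on $[-D,D]$. Call $\{|\hat t|\le D,\ |\hat x-\cA_j(\hat t)|<\eps\}$ the $j$th \emph{tube}. Decrease $\eps$ until each of the first $k$ tubes is at positive distance from all other tubes.

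The complement of the tubes in $[-D,D]\times[-D',\infty)$ is covered by the interiors of finitely many vacant rectangles. By Proposition \ref{pFence}, no path meets it. A path that visits the $j$th tube, $j\le k$, must therefore leave it through one of its two ends. By Proposition \ref{pLevel}(2), its level is $H_0-j+\frac12$. This proves (2) with $H_0$ in place of $H$.

The sea $Z_i$ contains a boundary face of height $H_0-i$. By Proposition \ref{pCorner} this face is on the bottom or left side. Hence no $*$-path in $\{h<H_0\}$ joins the lower left corner to the upper right corner. It follows that $\Gamma_j^b$ ends on the left side for every $j<H_0$, since otherwise its lower border would give such a $*$-path. In particular $\Gamma^b_{H_0-i}$ separates $Z_i$ from $Z_0$. Cover curves across gaps $i$ and $0$ by vacant rectangles. Their fences show that every column with $|\hat t|\le D$ contains faces of both seas with $\hat x\ge-D'$ and $x\le0$. So $\Gamma^b_{H_0-i}$ crosses each such column, necessarily in the $i$th tube. This proves (1) with $H_0$ in place of $H$, and it shows that $H\ge H_0$.

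Suppose that $H>H_0$. Then $\Gamma^b_{H_0}$ cuts off a region at the lower left corner, and $\Gamma^t_{H_0}$ cuts off a disjoint region at the upper right corner. The first region contains $Z_1$. By Proposition \ref{pLevel}(2), $\Gamma^b_{H_0}$ does not cross column $0$ between $Z_1$ and $Z_0$, so this region also contains $Z_0$. Now apply everything above to the configuration rotated by $\pi$. Its top sea and $Z_0$ both contain a fence around the centre and reach the boundary, so they coincide. Hence $Z_0$ also lies in the second region, which is a contradiction. Thus $H=H_0$, and (3) is Proposition \ref{pCentre}.
\end{proof}

\section{Formulas for the correlation kernel}\label{sForm}
The vertices of the face $(t,x)$ at offsets $(0,2j-1)$ and $(2j-1,0)$ are denoted by $\mathrm w_j(t,x)$ and $\mathrm b_j(t,x)$, for $j=0,1$. A function on white vertices is thus a sequence of maps $\psi(t):\Z\to\mathbb C^2$. Let $z$ be the shift, $z\psi(x)=\psi(x+1)$. A matrix function $f(z)$ acts with kernel $f(x,y)=\oint f(z)z^{x-y}\frac{dz}{2\pi iz}$. Define
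\begin{equation}\label{Kast}
\begin{aligned}
(K\psi)_0(t)&=a\psi_0(t)-\psi_0(t+1)+(a-z^{-1})\psi_1(t),\\
(K\psi)_1(t)&=(a-z)\psi_0(t)-a\psi_1(t)+\psi_1(t-1).
\end{aligned}
\end{equation}
The moduli of the entries are the edge weights, and the signs multiply to $-1$ around each square. So the restriction $K_{AD}$ is a Kasteleyn matrix. Let
\[
T=\begin{pmatrix}a&a-z^{-1}\\a-z&a+2/a-z-z^{-1}\end{pmatrix},\qquad M=(z+T)(1+zT)^{-1},\qquad\mathsf e=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
Since $\det T=1$ and $\det(z+T)=\det(1+zT)=2z/c$, the matrices $T^{\pm1}$ and $M^{\pm1}$ are Laurent polynomials. Let $\lambda$ be the root of $\lambda+\lambda^{-1}=2/c-z-z^{-1}$ with $|\lambda|<1$, let $\Pi$ be its spectral projection, and put $P=1-\Pi$. Then
\[
T=\lambda\Pi+\lambda^{-1}P,\qquad M=w\Pi+w^{-1}P,\qquad w=\frac{z+\lambda}{1+z\lambda}.
\]
On $|z|=1$ the matrix $T$ is positive definite, $\Pi$ is orthogonal and $|w|=1$. Put $\chi=\ind_{x<0}$ and $\bar\chi=1-\chi$.

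Contour integral formulas for the inverse Kasteleyn matrix and related kernels appear in \cite{CJ,DK}. The following operator form suits our purpose and can be checked directly.

\begin{lemma}\label{lExact}
On the vertices of $AD$ we have $aK_{AD}^{-1}=\cK-\mathsf e$, where
\[
\cK(t,s)=T^tM^m\chi M^{-m}T^{-s}-\ind_{t>s}T^{t-s}.
\]
\end{lemma}
\begin{proof}
Fix $\mathrm b_j(s,y)\in AD$, so that $|y-s+j|\le2m$, and let $\delta$ be the unit mass at $(s,y,j)$. By \eqref{Kast}, the equation $K\psi=a\delta$ in the plane says that $\varphi=\psi+\mathsf e\delta$ satisfies $\varphi(t+1)=T(\varphi(t)-\delta(t))$. The function $\varphi=\cK\delta$ does so. It remains to show that $\psi$ vanishes on the white neighbours of $AD$. These satisfy either $x=t+2m$ with $t\ge-2m$, or $x=t-2m-1$ with $t\le2m$.

The projections are analytic at $0$ and at $\infty$, and $\lambda$ has a simple zero at both points. From $(z+\lambda)(1+z\lambda)=2z\lambda/c$ we see that $w$ has a double zero at $0$ and a double pole at $\infty$. Hence $T^tM^m$ contains only powers $z^k$ with $-|2m+t|\le k\le|2m-t|$.

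In the first case, row $x$ of $T^tM^m\chi$ is therefore zero. For $r=t-s>0$, the remaining term is minus the coefficient of $z^{-r-d}$ in column $j$ of $T^r$, where $d=2m-y+s\ge j$. It vanishes, because column $0$ of $T$ has no $z^{-1}$ term. Also $\mathsf e\delta$ vanishes at this vertex.

In the second case, row $x$ of $T^tM^m\bar\chi$ is zero, so row $x$ of $\cK(t,s)$ is that of $\ind_{t\le s}T^{t-s}$. For $r=s-t\ge0$ we need the coefficient of $z^{r+d}$ in column $j$ of $T^{-r}$, where $d=y-s+2m+1\ge1-j$. Column $1$ of $T^{-1}$ has no $z$ term. So the coefficient vanishes unless $r=d=0$ and $j=1$, and then it equals $\mathsf e\delta$.
\end{proof}

The symbol of $K$ in the plane, at $(e^{i\theta_1},e^{i\theta_2})$, is a unitary matrix times
\begin{equation}\label{symbol}
\big(|a-e^{i\theta_1}|^2+|a-e^{i\theta_2}|^2\big)^{1/2}\asymp v+|\theta_1|+|\theta_2| .
\end{equation}
So $K$ has a bounded inverse $G$ on $\ell^2$. By the same recursion, $aG=\mathcal G-\mathsf e$ with $\mathcal G(t,s)=T^{t-s}(P-\ind_{t>s})$.

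Define $\mu$ by $\lambda(1)=e^{-\mu}$. Then $\cosh\mu=1/c-1$ and $\tanh(\mu/2)=v$, so $\mu\ge2v$. Put
\begin{gather*}
\Lambda=e^\mu\lambda,\quad\alpha_t=\Lambda^tw^m\Pi,\quad\gamma_t=(e^\mu/\lambda)^tw^{-m}P,\quad A(t)=\alpha_t\chi,\quad B(s)=\chi\alpha_{-s}^*,\\
\cH(t,s)=\ind_{t>s}\Lambda^{t-s}\Pi,\qquad\cH^-(t,s)=\ind_{t<s}(e^{-2\mu}\Lambda)^{s-t}P .
\end{gather*}
A superscript $\circ$ denotes multiplication of a kernel by $e^{\mu(t-s)}$. The identity $\chi-P=\Pi\chi\Pi-\Pi\bar\chi P-P\bar\chi\Pi-P\bar\chi P$ gives
\begin{equation}\label{split}
\begin{gathered}
\mathcal G^\circ=\ind_{t=s}P-\cH+\cH^-,\qquad\cK^\circ=\mathcal G^\circ+AB-\mathcal E,\\
\mathcal E(t,s)=\alpha_t\bar\chi\gamma_{-s}^*+\gamma_t\bar\chi\alpha_{-s}^*+\gamma_t\bar\chi\gamma_{-s}^* .
\end{gathered}
\end{equation}

Let $\mathsf n_{t,x,0}$ indicate that $\mathrm w_0\mathrm b_0(t,x)$ is a dimer, and let $\mathsf n_{t,x,1}$ indicate that $\mathrm w_1\mathrm b_1(t,x)$ is not a dimer. Then
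\begin{equation}\label{incr}
h(t,x)-h(t,x-1)=\mathsf n_{t,x,0}+\mathsf n_{t,x-1,1}-1 .
\end{equation}
Let $\Phi>-1$ be a function of the site $(t,x,j)$. Multiply the weight of the first edge by $1+\Phi$ and divide that of the second by $1+\Phi$. Call the new Kasteleyn matrix $K'$. Since $K$ equals $a$ on the first edge and $-a$ on the second, Kasteleyn's theorem and the resolvent identity give
\begin{equation}\label{gen}
\E\prod(1+\Phi)^{\mathsf n}=\det(1+\Phi\cK),\qquad aK'^{-1}=aK_{AD}^{-1}-\cK(1+\Phi\cK)^{-1}\Phi\cK .
\end{equation}
The second formula holds between columns on which $\Phi$ vanishes.

\section{Asymptotics of the kernel}\label{sAs}
Fix a large $\Theta$, and put $\varrho=3\Theta+3$ and $\II=[-mv-\Theta p,\Theta p]\cap\Z$. Let $J$ be the least power of $2$ above $\log^{20}N$. A quantity is \emph{negligible} if it is at most $Ce^{-(\log N)^5/C}$. We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms.

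\begin{lemma}\label{lAs}
The following hold uniformly for $|t|,|s|\le\Theta q$, $q/(4J)\le r\le2\Theta q$ and $1\le\kappa\le\log^5N$.
\begin{enumerate}
\item[(a)] The sums $\sum_k(1+k^2)\|P(k,0)\|^2$ and $\sum_k(1+|k|)e^{\varrho|k|/p}\|P(k,0)\|$ are $O(L)$.
\item[(b)] With $y=\hat x-u/p$, we have $p\,\alpha_t(x,u)=\Ai_{t/q}(y)\Pi(1)+O(N^{-1}e^{-\varrho y})=O(e^{-\varrho y})$.
\item[(c)] With $y=\hat x-\hat x'$, the matrix $p\,(\Lambda^r\Pi)(x,x')$ is $O(Je^{C\kappa^2r/q-\kappa|y|})$. It also equals $g_{r/q}(y)\Pi(1)+O(J^CN^{-1}e^{-|y|})$.
\item[(d)] $\|\gamma_t(x,u)\|\le Cv\exp(-\mu mv/C+\mu(x-u)/2)$.
\item[(e)] The restrictions of $\mathcal E(t,s)$ and $\cH^-(t,t+r)$ to $\II\times\II$ have negligible trace norm.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $z=e^\xi$, $\xi=\rho+i\theta$ with $|\theta|\le\pi$, and $\lambda=e^{-\nu}$. Then $\cosh\nu+\cosh\xi=1/c$, and $\nu$ is analytic for $|\rho|<\mu$. Put $\sigma=c(1-\cosh\xi)$ and $Q=c\sinh\nu$. Direct computation gives
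\begin{gather*}
Q^2=(v^2+\sigma)(1+\sigma),\qquad\nu'=-\frac{c\sinh\xi}Q,\qquad P=\frac12+\frac{c(T-\cosh\nu)}{2Q},\\
(\log w)'=\Omega(\nu):=\frac{2\cosh\nu-1/c}{\sinh\nu},\qquad\Omega(\mu)=v,\qquad\Omega'(\nu)=\frac{(1+c)v^2+\sigma}{Q^2}.
\end{gather*}
For $|\rho|\le v/2$ we have $|Q|\asymp v+|\theta|$, and the entries of $c(T-\cosh\nu)$ are $O(v+|\xi|)$. In this strip, therefore, $P=O(1)$, $P'=O(1/(v+|\theta|))$, and both $\nu'$ and $(\log w)''$ are $O(c)$. Parseval's identity on $\rho=\pm v/2$ gives $\sum k^2e^{v|k|}\|P(k,0)\|^2\le CL$. With the Cauchy--Schwarz inequality, this proves (a).

By Cauchy's estimate, $\nu^{(l+1)}$ and $(\log w)^{(l+2)}$ are $O(c/v^l)$ for $|\rho|\le v/4$. Put $\xi=\zeta/p$. For $|\zeta|\le N/4$, Taylor's theorem and the choice of $p$ and $q$ give
\begin{equation}\label{taylor}
q\log\Lambda=\zeta^2+O\Big(\frac{|\zeta|^4}{N^2}\Big),\quad m(\log w-v\xi)=-\frac{\zeta^3}3+O\Big(\frac{|\zeta|^5}{N^2}\Big),\quad\Pi=\Pi(1)+O\Big(\frac{|\zeta|}N\Big).
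\end{equation}
Let $d(k)=q(\nu(ik/p)-\mu)$. Integrating $\nu'$ shows that $d(k)\ge k^2/(C(1+|k|/N))\ge(|k|-1)/C$. On the imaginary axis, $\nu$ and $(\log w)'$ are real, and $\Omega'\ge1/(1+\sigma)\ge\frac12$. Also $m/p\ge2q/3$. Expanding in the real direction, we find for $\zeta=\kappa'+ik$ with $|\kappa'|\le N/4$ that
\begin{equation}\label{decay}
\begin{aligned}
q\log|\Lambda|&=-d(k)+O(\kappa'^2),\\
m\re(\log w-v\xi)&\le-|\kappa'|d(k)/3+C|\kappa'|^3\qquad\text{if }\kappa'<0 .
\end{aligned}
\end{equation}
Now $p\,\alpha_t(x,u)=\frac1{2\pi i}\int e^{y\zeta}\Lambda^te^{m(\log w-v\xi)}\Pi\,d\zeta$, taken along $\re\zeta=-\varrho$, $|k|\le\pi p$. By \eqref{decay} the integrand is $O(e^{-\varrho y-d(k)})$. We discard $|k|>N^{1/5}$ and use \eqref{taylor} on the rest. Since $\Ai_t(y)=\frac1{2\pi i}\int e^{y\zeta+t\zeta^2-\zeta^3/3}d\zeta$, this proves (b). The same argument for $\Lambda^r\Pi$, on the lines $\re\zeta=\pm\kappa$ and $\re\zeta=\pm1$, proves (c).

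For (d), integrate over $\rho=\mu/2$. There $\cosh\re\nu\ge\re\cosh\nu\ge(2-\cos\theta)\cosh(\mu/2)$, because $1/c=2\cosh^2(\mu/2)$. Hence $\mu/2\le\re\nu\le\mu+C$ and $\re\nu\ge|\theta|/C$. It follows that $|z\lambda|\le1$ and $\|P\|\le Ce^\mu$. We have
\[
|z+\lambda|^2-|1+z\lambda|^2=(|z|^2-1)(1-|\lambda|^2)+4\im z\im\lambda .
\]
The last term is nonnegative, as the imaginary part of the equation for $\lambda$ shows. So $|w|^2\ge1+\frac14(e^\mu-1)(1-|\lambda|^2)$. Treating $\mu\le1$ and $\mu\ge1$ separately, we get $\log|w|\ge v\re\nu/C$. Since $mv\ge2Nq/3$, the factor $w^{-m}$ dominates, and $\|\gamma_t(z)\|\le Ce^{-mv(\mu+|\theta|)/C}$. Integration gives (d).

In each term of $\mathcal E$, factor $\bar\chi$ using the weights $e^{\pm\mu u/4}$, with the growing weight next to a factor $\gamma$. By (b) and (d), the product of the two Hilbert--Schmidt norms is at most $Ce^{-\mu mv/C}\le Ce^{-N^3/C}$. Finally, $\cH^-(t,t+r)$ is a positive operator. Its trace over $\II$ is at most $Cmv\,e^{-2\mu r}J/p\le CJqv\,e^{-qv/J}$, which is negligible by \eqref{scales}.
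\end{proof}

\section{Tilted measures}\label{sTilt}
A \emph{tilt} consists of a set of rescaled times $\mathcal T\subset J^{-1}\Z\cap(-\Theta,\Theta)$ and of functions $\Phi_t:\R\to[-\frac34,\frac34]$, $t\in\mathcal T$. Each function is supported in the interior of the rescaled interval $\II$ and satisfies $\|\Phi_t'\|_\infty+\|\Phi_t'\|_{L^2}\le\Theta$. At most $\Theta$ of them take positive values. We identify $\mathcal T$ with the corresponding set of columns, and put
\[
F=\prod_{t\in\mathcal T}\prod_x(1+\Phi_t(\hat x))^{h(t,x)-h(t,x-1)},\qquad F_\infty=\prod_{t\in\mathcal T}\prod_i\big(1+\Phi_t(\cA_i(t))\big).
\]
As an operator, $\Phi$ multiplies by $\Phi_t(\hat x)$ at the sites $(t,x,0)$ and $(t,x-1,1)$. Put $\tP=(1+\Phi P)^{-1}\Phi=\Phi-\tP P\Phi$. This operator has norm at most $3$, and it is supported on $\II\times\II$ in each column.

\begin{lemma}\label{lLap}
Uniformly over tilts, $\E F=\E F_\infty+o(1)$. If $\E F\ge1/C$, then $(1+\Phi\cK^\circ)^{-1}$ has norm at most $N$ on $\mathcal T\times\II$, for large $N$.
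\end{lemma}
\begin{proof}
Lemma \ref{lAs}(a) gives, in each column,
\begin{equation}\label{comm}
\|[P,\Phi]\|\le C/N,\qquad\|[P,\Phi]\|_2^2\le C/N .
\end{equation}
The same bounds hold for $f=\log(1+\Phi)$, and for $e^{sf}$ with $0\le s\le1$. In one column, with the inverse taken on the range of $P$,
\[
\frac d{ds}\log\det(1+(e^{sf}-1)P)=\tr fP+\tr\big[(Pe^{sf}P)^{-1}Pe^{sf}\Pi fP\big]=\sum_xf(\hat x)+O(1/N).
\]
So \eqref{incr} and \eqref{gen} give $\E F=(1+O(J/N))\det(1+\tP(\cK^\circ-P))$. By \eqref{split}, on $\mathcal T\times\II$,
\[
1+\tP(\cK^\circ-P)=(1-\tP\cH)(1+X),\qquad X=(1-\tP\cH)^{-1}\tP(AB+\cH^--\mathcal E).
\]
The first factor is triangular in time and has determinant one.

Embed sequences isometrically as step functions of $\hat x$, or of $-u/p$ for the variable between $A$ and $B$. Write \eqref{airy}, tensored with the rank one projection $\Pi(1)$, as $A_\infty B_\infty-\cH_\infty$. We claim that
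\begin{equation}\label{approx}
\|\tP\cH-\Phi\cH_\infty\|+\|\tP A-\Phi A_\infty\|_2+\|B-B_\infty\|_2\le J^C/N .
\end{equation}
With $\Phi$ in place of $\tP$, this follows from Lemma \ref{lAs}(b),(c) and Schur's test. To make the replacement, note that $P\Phi\cH=[P,\Phi]\cH$ is controlled by \eqref{comm}. Similarly $P\Phi A=[P,\Phi]A$, whose entries are $O(e^{-\varrho(\hat x-u/p)}/(pN))$ by Lemma \ref{lAs}(a),(b). This proves the claim.

The off-diagonal blocks of $(1-\Phi\cH_\infty)^{-1}$ are products of one $\Phi_t$, heat kernels, and factors $1+\Phi_s$. They are bounded, so this inverse has norm $O(J)$. By \eqref{approx}, the same holds for $(1-\tP\cH)^{-1}$. With $X_\infty=(1-\Phi\cH_\infty)^{-1}\Phi A_\infty B_\infty$, we conclude that
\[
\|X-X_\infty\|_1\le J^C/N,\qquad\det(1+X_\infty)=\E F_\infty .
\]

All derivatives of the kernel $\Ai_{-s}(u+y)$ decay exponentially on $u>0$, $y>-\Theta$. Truncating in $u$ and approximating by piecewise polynomials, we see that the $k$th singular value of $X_\infty$ is at most $C_lJ^Ck^{-l}$ for every $l$, with $C$ independent of $l$. Hence $\log\det(1+|X_\infty|)\le C_l'J^{2C/l}$, which is $o(\log N)$ for large $l$.

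The inequality $|\det(1+X_\infty+Y)|\le\det(1+|X_\infty|)\det(1+|Y|)$ of \cite{SS} and Cauchy's estimate now show that $Y\mapsto\det(1+X_\infty+Y)$ is $N^{o(1)}$-Lipschitz on $\{\|Y\|_1\le2\}$. This proves the first assertion. Applied to rank one perturbations of $X$, the same bound gives $|\det(1+X)|\,\|(1+X)^{-1}\|\le N^{o(1)}$, which proves the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pLin}]
By summation by parts, the exponential of a small linear combination of finitely many of these variables is the functional $F$ of a tilt. So Lemma \ref{lLap} gives convergence of the joint moment generating function near the origin.
\end{proof}

Now fix a rectangle $S$ and a dyadic $\delta>0$. Let $\cV_\delta$ be the event that no curve meets $(t_1-3\delta,t_2+3\delta)\times(x_1-3\delta,x_2+3\delta)$. Let $\phi$ be the trapezoid function which equals $1$ on $[x_1-2\delta,x_2+2\delta]$ and has support $[x_1-3\delta,x_2+3\delta]$. Let $\mathcal T$ consist of either the even or the odd multiples of $1/J$ in $(t_1-3\delta,t_2+3\delta)$, and take $\Phi_t=2^{-\phi}-1$. For $\Theta$ large this is a tilt. The measure $\Q=F\,\P/\E F$ is a dimer measure, with Kasteleyn matrix $K'$.

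\begin{lemma}\label{lTilt}
We have $F\to\ind_{\cV_\delta}$ in $L^2$. Suppose also that $\P(\cV_\delta)>0$. Let $t,s$ be columns with $\hat t,\hat s\in[t_1-\delta,t_2+\delta]$ which lie between the same two consecutive columns of $\mathcal T$, at distance at least $q/(4J)$ from both. Then $a(K'^{-1}-G)^\circ(t,s)$ has negligible trace norm on $\II'=\{x:\hat x\in[x_1-\delta,x_2+\delta]\}$.
\end{lemma}
\begin{proof}
Define $F^{(k)}$ like $F$, but with times in $2^{-k}\Z$ and with $\min(x_2,k)$ in place of $x_2$. The products $F^2$, $FF^{(k)}$ and $(F^{(k)})^2$ come from tilts. Hence $\E(F-F^{(k)})^2=\E(F_\infty-F^{(k)}_\infty)^2+o(1)$. For fixed $k$, $F^{(k)}\to F_\infty^{(k)}$ almost surely and the second moments converge, so the convergence holds in $L^2$. By continuity of the curves, $F_\infty$ tends boundedly to $\ind_{\cV_\delta}$ as $n\to\infty$, and so does $F_\infty^{(k)}$ as $k\to\infty$. The first assertion follows.

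For the second, use \eqref{gen}. By Lemmas \ref{lAs}(e) and \ref{lLap}, we may drop $\mathcal E$ everywhere, and $\cH^-$ from the resolvent term, at negligible cost. Put $\cL=AB-\cH$. What remains is $U(t)+\cH(t,s)$, where $U$ solves
\[
U(t')=\cL(t',s)-\sum_{r\in\mathcal T}\cL(t',r)\tP_rU(r).
\]
Define $B'=B(s)-\sum_{r\in\mathcal T}B(r)\tP_rU(r)$, and define $A'$ recursively by
\[
A'(t')=A(t')+\sum_{r\in\mathcal T}\cH(t',r)\tP_rA'(r).
\]
Every column $r\in\mathcal T$ before $t$ has $\cH(r,s)=0$. By induction $U(r)=A'(r)B'$ for these columns, and therefore $U(t)+\cH(t,s)=A'(t)B'$. Lemma \ref{lLap} gives $\|B'\ind_{\II}\|_2\le N^C$, and its proof gives $\|\tP_rA'(r)\|_2\le J^C$. So it suffices to show that $\|\ind_{\II'}A'(t)\|_2$ is negligible.

Let $r_1>\dots>r_k$ be the last $k=\lceil\log^5N\rceil$ columns of $\mathcal T$ before $t$. Put $r_0=t$ and $Y_j=\ind_{\II'}\Lambda^{t-r_j}\Pi$. The recursion says that $Y_{j-1}A'(r_{j-1})=Y_j(1+\tP)A'(r_j)$. Since $Y_jP=0$ and $\tP=\Phi(1+P\Phi)^{-1}$, we have
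\[
Y_j(1+\tP)A'(r_j)=\tfrac12Y_jA'(r_j)+Y_j(\Phi+\tfrac12)(1+P\Phi)^{-1}A'(r_j).
\]
The function $\Phi+\frac12$ vanishes within rescaled distance $\delta/2$ of $\II'$. Take $\kappa=\log^5N$ in Lemma \ref{lAs}(c), and note that $\kappa^2k/J\to0$. The kernel of $Y_j(\Phi+\frac12)$ is then at most $CJp^{-1}e^{-\kappa|y|}\ind_{|y|\ge\delta/2}$. The operator $(1+P\Phi)^{-1}A'(r_j)=(1-P\tP)A'(r_j)$ is the sum of $A(r_j)$, which obeys Lemma \ref{lAs}(b), and an operator of Hilbert--Schmidt norm at most $J^C$. So the last term in the display is negligible in Hilbert--Schmidt norm. Iterating, $\ind_{\II'}A'(t)$ differs negligibly from $2^{-k}Y_kA'(r_k)$, whose Hilbert--Schmidt norm is at most $2^{-k}J^C$.
\end{proof}

\section{Clusters and the Ising model}\label{sIsing}
For a finite set $\mathsf E$ of bonds, let $K^{\mathsf E}=K+V$ be obtained from $K$ by deleting the $a$-edges of these bonds and multiplying their $b$-edges by $b_*$. If a dimer measure $\Q$ with Kasteleyn matrix $K'$ has the original weights on $\mathsf E$, then
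\begin{equation}\label{closed}
\Q(\mathsf E\text{ is closed})=b_*^{-|\mathsf E|}\det(1+VK'^{-1}).
\end{equation}
Indeed, suppose that a bond carries no dimer, one $b$-dimer, two dimers or one $a$-dimer. Its weight times its probability of being closed is then $b_*^{-1}$, $1$, $b_*$ or $0$, respectively. If $\mathsf E$ is the edge boundary of a set $\Sigma$ of blocks, the modified graph has no edge leaving $\Sigma$. So, given that $\mathsf E$ is closed, the law of $\omega$ and of the height increments inside $\Sigma$ does not depend on the weights elsewhere. We call it the \emph{free measure} on $\Sigma$.

The next bound is in the spirit of the estimates for the Kac--Ward operator in \cite{Lis}.

\begin{lemma}\label{lNorm}
For every $\mathsf E$, we have $\|(K^{\mathsf E})^{-1}\|\le L$ in the plane.
\end{lemma}
\begin{proof}
Each vertex lies on one horizontal and one vertical bond. So $K^{\mathsf E}=b_*(O_1+O_2)$, where $O_1$ and $O_2$ are direct sums of orthogonal $2\times2$ matrices. Let $O_k^0$ be the signed permutation matrix formed by the signs of the $b$-edges in $O_k$. For a real unit vector $\psi$, the angle between $O_k\psi$ and $O_k^0\psi$ is at most $\vartheta=\arctan a$. The Kasteleyn condition on blocks makes $(O_1^0+O_2^0)/\sqrt2$ orthogonal, so $O_1^0\psi\perp O_2^0\psi$. The angle between $O_1\psi$ and $O_2\psi$ is thus at most $\pi/2+2\vartheta$. Hence $\|K^{\mathsf E}\psi\|^2\ge2-2\sin2\vartheta=2v^2$. The same argument applies to the transpose.
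\end{proof}

Since $(K^{\mathsf E})^{-1}-G=-(K^{\mathsf E})^{-1}VG$, the free measures on growing boxes converge locally. Their limit $\Psm$ has inverse Kasteleyn matrix $G$.

Let $\eta$ be the set of odd bonds and put $\tau_u=(-1)^{h(u)-1/2}$. Define $\beta$ by $\sinh2\beta=a$, so that $\beta$ is subcritical for the Ising model on $\Z^2$. By \eqref{six}, the triple $(\tau,\eta,\omega)$ has weight
\begin{equation}\label{drc}
(\sinh2\beta)^{|\eta|}(\cosh2\beta-1)^{|\omega\setminus\eta|}\,\ind\{\eta\subset\omega,\ \tau\text{ is constant on clusters}\}.
\end{equation}
Under $\P$, the values of $\tau$ on boundary blocks are prescribed, and $\eta$ has odd degree exactly at the endpoints of the paths. Under the free measure on a box, $\tau$ is unconstrained and $\eta$ is even. Every such triple occurs, because $\eta$ determines the parity of $h$ on faces, and then $h(u)-h(f)=\frac12\tau_u(-1)^{h(f)}$.

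For two Ising configurations $\sigma,\sigma'$ with product $\tau$, we have
\[
e^{\beta(\sigma_u\sigma_{u'}+\sigma'_u\sigma'_{u'})}=1+\ind_{\tau_u=\tau_{u'}}(\cosh2\beta-1+\sigma_u\sigma_{u'}\sinh2\beta).
\]
Expand the product over the edges of a finite graph $\mathbb G$ and sum over $\sigma$. We find that the total weight \eqref{drc}, with $\eta$ even, is $2^{-|\mathbb G|}Z(\mathbb G)^2$. Here $Z$ is the Ising partition function and $|\mathbb G|$ is the number of vertices. We also find that $u$ and $u'$ are connected with probability $\E\,\tau_u\tau_{u'}=\langle\sigma_u\sigma_{u'}\rangle^2$. Both facts hold for edge dependent couplings $\beta_e$.

Let $\varphi$ be the FK-Ising measure on $\Z^2$ at inverse temperature $\beta$. We use two known estimates. First, for boxes $X,Y$ of side $O(L)$ at distance $r$,
\begin{equation}\label{FK}
\varphi(X\leftrightarrow Y)\le Ce^{-r/(CL)} .
\end{equation}
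With the characteristic length in place of $L$, this is \cite[Proposition 2.12]{DM}. For $a\ge\frac12$, the characteristic length is comparable to the correlation length by \cite[Theorem 1.3]{DM}, and the latter is $1/\mu\asymp L$, see \cite{BD}. Smaller $a$ follows by monotonicity. Second, at criticality an annulus of aspect ratio $2$ contains a dual circuit with probability at least $1/C$, under any boundary condition \cite{DHN}. By monotonicity this also holds at $\beta$.

\begin{lemma}\label{lDecay}
For boxes $X,Y$ of side $\lceil L\rceil$ at distance $r$, we have $\Psm(X\leftrightarrow Y)\le Ce^{-r/(CL)}$.
\end{lemma}
\begin{proof}
We use the merging argument of \cite{DLQ} in a large box $\mathbb G$. The union of the clusters meeting $Y$ equals a given set $\Sigma$, disjoint from $X$, with probability $W(\Sigma)Z(\mathbb G\setminus\Sigma)^2/Z(\mathbb G)^2$. The factor $W(\Sigma)$ involves only couplings inside $\Sigma$. By Griffiths' inequality, this probability decreases in $\beta_e$ for $e\subset X$. So sending the couplings in $X$, and then those in $Y$, to infinity can only increase the connection probability. It is therefore at most $\varphi_{\mathbb G}(X\leftrightarrow Y\mid X,Y\text{ open})^2$.

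We may assume that the doubled boxes $2X$ and $2Y$ are disjoint. Whatever the other edges are, the annuli $2X\setminus X$ and $2Y\setminus Y$ contain dual circuits with probability at least $1/C$. Outside the innermost such circuits, the configuration is dominated by $\varphi$. So the conditional probability is at most $C\varphi(2X\leftrightarrow2Y)$, and \eqref{FK} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pHole}]
Fix a face $f$ touching $S_n$. Let $\mathbb G_j$ be the squished graph with the clusters of all boundary blocks of height other than $j+\frac12$ deleted. Let $\mathcal R_j$ be the event that some curve in the square $[-1,2n+1]^2$ joins $f$ to a boundary block of height $j+\frac12$ and avoids the deleted clusters. At least one $\mathcal R_j$ occurs. At most two occur, since the paths of an intermediate level separate lower boundary blocks from higher ones.

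If a fence around $S$ is not joined to the boundary, an open cycle surrounds it. This cycle lies in $\mathbb G_j$ for some $j$ such that $\mathcal R_j$ occurs. Indeed, if its cluster reaches the boundary, let $j+\frac12$ be its height. Otherwise any $j$ for which $\mathcal R_j$ occurs will do. The event $\mathcal R_j$ is determined by the deleted clusters, and $\sum_j\P(\mathcal R_j)\le2$. So it suffices to bound, uniformly in $j$ and in the deleted clusters, the conditional probability that an open cycle of $\mathbb G_j$ surrounds a fence around $S$.

As in \cite{GJ,Kl}, let $\eta_2$ be a uniform even subgraph of $\omega\cap\mathbb G_j$, and put $\eta_1=(\eta\cap\mathbb G_j)\triangle\eta_2$. On the event in question, adding the cycle to $\eta_2$ changes the parity of its number of crossings with a curve from the fence to the boundary. So, with probability at least $\frac12$, $\eta_2$ contains a cycle surrounding $S_n$.

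Suppose that $\omega\cap\mathbb G_j$ has $k$ clusters, of which $k_\partial\le4$ contain boundary blocks. There are $2^{k-k_\partial}$ choices of $\tau$, and $2^{|\omega\cap\mathbb G_j|-|\mathbb G_j|+k}$ even subgraphs. Summing \eqref{drc} over $\tau$ and $\omega$, we see that $(\eta_1,\eta_2)$ has weight proportional to $(\tanh\beta)^{|\eta_1|+|\eta_2|}$, up to a factor in $[\frac1{16},1]$. So the law of $\eta_2$ is at most $16$ times the measure on even subgraphs with weights $(\tanh\beta)^{|\eta_2|}$. That measure is the law of a uniform even subgraph of the FK-Ising configuration on $\mathbb G_j$ \cite{GJ}, so it is dominated by $\varphi$. The diameter of $S_n$ is at least $NL/C$. By \eqref{FK}, a $\varphi$-open cycle surrounds it with probability at most $\sum_{l\ge N/C}Cl^Ce^{-l/C}$, which tends to zero.
\end{proof}

\section{Fences in vacant rectangles}\label{sFence}
Put $\ell=\lceil L\log^2N\rceil$. For a box $R$ of blocks, let $R^{k}$ be its $k\ell$-neighbourhood, and let $\Sigma(R)$ be the union of the clusters that meet $R$.

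\begin{lemma}\label{lLocal}
Let $R$ have sides at most $N^CL$. Let $\Q$ be a dimer measure whose Kasteleyn matrix $K'$ agrees with $K$ on $R^7$. Suppose that the restriction $E$ of $K'^{-1}-G$ to $R^7$ satisfies $\|E\|_2\le Le^{-\log^2N}$. Then $\Q(\Sigma(R)\not\subset R^1)\le N^Ce^{-(\log N)^2/C}$. The same bound holds for the total variation distance between the laws of the height increments inside $R$ under $\Q$ and $\Psm$.
\end{lemma}
\begin{proof}
Take $C/\ell$-Lipschitz cutoffs $\psi$ and $\psi_1$, equal to $1$ on $R^2$ and $R^5$ and supported in $R^3$ and $R^6$, respectively. Their commutators with $K$ have norm $O(1/\ell)$. Since $KE=0$ and $EK=0$ in the interior of $R^7$,
\[
\hat E:=K\psi E\psi K=[K,\psi]E[\psi,K]=[K,\psi]\,G\,[K,\psi_1]\,E\,[\psi,K].
\]
By \eqref{symbol} and Parseval's identity, $\sum_{k\in\Z^2}|k|^2\|G(k,0)\|^2\le CL^2$. The commutators on the two sides of $G$ are supported at distance at least $\ell\ge L$ from each other. Therefore
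\[
\|\hat E\|_1\le C\ell^{-3}|R^7|^{1/2}\|E\|_2\le N^CL^{-1}e^{-\log^2N}.
\]
Let $R\subset\Sigma\subset R^1$, and let $\mathsf E$ be the edge boundary of $\Sigma$. The event $\{\Sigma(R)=\Sigma\}$ is the intersection of $\{\mathsf E\text{ is closed}\}$ with an event inside $\Sigma$. By \eqref{closed} and the identity $\psi E\psi=G\hat EG$,
\[
\frac{\Q(\Sigma(R)=\Sigma)}{\Psm(\Sigma(R)=\Sigma)}=\frac{\det(1+V(G+E))}{\det(1+VG)}=\det\big(1+(G-(K^{\mathsf E})^{-1})\hat E\big).
\]
By Lemma \ref{lNorm} this is $1+O(N^Ce^{-\log^2N})$, uniformly in $\Sigma$. On this event the two conditional laws inside $\Sigma$ agree. Lemma \ref{lDecay} gives $\Psm(\Sigma(R)\not\subset R^1)\le N^Ce^{-(\log N)^2/C}$. Summing over $\Sigma$ proves both assertions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pFence}]
As $\delta\downarrow0$, the events $\cV_\delta$ increase to the event that $S$ is vacant. So it suffices to work on $\cV_\delta$, and we may assume that it has positive probability. Let $\Q_0$ and $\Q_1$ be the tilted measures for the even and the odd grid. By Lemma \ref{lTilt}, both functionals $F$ exceed $\frac12$ whp on $\cV_\delta$. For any events $\mathcal D,\mathcal D_l$ and any $k,k_l\in\{0,1\}$, we thus have
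\begin{equation}\label{transfer}
\P(\mathcal D\cap\cV_\delta)=\P(\cV_\delta)\Q_k(\mathcal D)+o(1),\qquad\P\Big(\cV_\delta\cap\bigcup_l\mathcal D_l\Big)\le C\sum_l\Q_{k_l}(\mathcal D_l)+o(1).
\end{equation}
Every column is at distance at least $q/(3J)$ from one of the two grids. For an event near that column we always use this grid.

Suppose first that $a\ge N^{-4}$. Write $S_n$ as a union of at most $N^C$ overlapping boxes $R$ of full height and of width at most $\ell$. Their height is at most $N^CL$ by \eqref{scales}. We have $\ell=o(p)$, $\ell=o(q/J)$ and $\mu\ell\le C\log^3N$. Lemma \ref{lTilt} bounds $\|E\|_2$ by $C\ell a^{-1}e^{C\mu\ell}$ times a negligible quantity, so Lemma \ref{lLocal} applies to each $R$. By \eqref{transfer}, whp on $\cV_\delta$ all clusters meeting $S_n$ stay within distance $\ell$ of it. The outer boundary of their union is the required fence. The second assertion of Lemma \ref{lLocal}, together with \eqref{transfer}, gives \eqref{indep}.

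Now suppose that $a<N^{-4}$. Here a first moment bound suffices, as in \cite{JM}. Consider the $O(m)$ bonds that leave $S_n$ or cross the given column inside $S$. They lie along three columns and two rows. We show that whp on $\cV_\delta$ all of them are closed.

A bond without $a$-dimers is open with probability at most $a^2$. Under $\Q_k$, an $a$-edge is a dimer with probability $|aG+aE|$, evaluated on that edge, where $E=K'^{-1}-G$. At $a=0$ the matrix $G$ vanishes between different blocks, so $aG=O(a^2)$ on $a$-edges. These two contributions sum to $O(ma^2)=O(N^3a)=o(1)$.

Let $\epsilon$ be the negligible bound in Lemma \ref{lTilt}. Along a column we need diagonal entries of $aE(t,t)$, and their absolute values sum to at most $\epsilon$. Along a row we need the edges $\mathrm w_1\mathrm b_0(t,x)$ and $\mathrm w_0\mathrm b_1(t,x)$. The equation $KE=0$ at $\mathrm b_0(t,x+1)$ reads
\[
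E(\mathrm w_1(t,x),\cdot)=aE(\mathrm w_0(t,x+1),\cdot)+aE(\mathrm w_1(t,x+1),\cdot)-E(\mathrm w_0(t+1,x+1),\cdot).
\]
So $|aE|\le(2a+e^{-\mu})\epsilon\le Ca\epsilon$ on the first edge. The equation $EK=0$ at $\mathrm w_0(t,x+1)$ gives the same bound on the second. A row therefore contributes $O(qa\epsilon)=O(N^2\epsilon)=o(1)$.

By \eqref{transfer}, whp on $\cV_\delta$ the faces around $S_n$ form a fence and $\mathbf d=0$. The same count shows that $\Psm(\mathbf d=0)\to1$, which gives \eqref{indep}.
\end{proof}

\section{Backtracking paths}\label{sBack}
A path might follow its own Airy curve, turn around far away, and return along another one. We exclude this with the FKG inequality \cite{FKG}.

The indicator of a dimer is an affine function of the full height function, so the weight of a matching is the exponential of an affine function of the heights. Fix the increments of $h$ along a segment of a column, and normalize the heights to vanish at one face of the segment. The boundary values are then fixed up to an additive constant. The admissible functions are closed under maxima and minima, and their weights satisfy the FKG lattice condition with equality. So events that increase in the normalized heights are positively correlated under the conditional law.

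\begin{proof}[Proof of Proposition \ref{pLevel}]
We omit the time $t$ from the notation.

(1) Choose disjoint intervals $I_1,I_2$ in a short interval $I_0\subset I$, and disjoint rectangular neighbourhoods of $I_1$ and $I_2$. In each neighbourhood select a fence around $I_k$ by a rule that depends only on $\omega$. Let $Y_k$ be $\bar h(I_k)$ minus the height of this fence, or $0$ if there is no fence.

Reversing $\tau$ inside the second fence preserves \eqref{drc}, and it reflects $h$ there in the height of the fence. So $(Y_1,Y_2)$ has the same law as $(Y_1,-Y_2)$. On the event that $I_0$ is vacant, both fences exist and have the same height whp, and $\bar h(I_1)-\bar h(I_2)\to0$. Hence
\[
\P(|Y_1|>\eps)\le2\P(|Y_1-Y_2|>\eps)\le2\P(I_0\text{ is not vacant})+o(1).
\]
If $I$ lies in gap $i$, then $\bar h(I)-H_i-Y_1\to0$ in probability. Shrinking $I_0$ proves the first claim. Proposition \ref{pLin} then gives $H_i=H_0-i$.

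(2) We prove the upper bound. For the lower bound one exchanges the two ends of the segment and uses decreasing events. Let $I=[x_2,x_2+\delta]$ with $\delta<1$. Let $\mathbf d$ be the increments along $I$, and let $j$ be the integer nearest to $\bar h(I)$. Define
\begin{align*}
\mathcal F&=\{\text{a $*$-path in $\{h>j\}$ joins the segment $[x_1,x_2]$ to the boundary}\},\\
\mathcal U&=\{\bar h([x_1-1,x_1])>\bar h(I)-\tfrac12\}.
\end{align*}
Given $\mathbf d$, both events are increasing. By Proposition \ref{pLin}, $[x_1,x_2]$ is vacant whp on $\mathcal U$. It then has a fence, and by (1) and Proposition \ref{pLin} the height of this fence is at most $j$. So $\P(\mathcal F\cap\mathcal U)\to0$.

Let $\cV$ be the event that $[x_1-1,x_2+1]$ is vacant, and let $\pi_0>0$ be its probability. Then $\mathcal U$ holds whp on $\cV$. Let $\Xi$ be the event that $\P(\mathcal U\mid\mathbf d)<\pi_0/2$, and let $\eps_\delta=\P(I\text{ is not vacant})$. Two applications of \eqref{indep} give
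\[
\P(\Xi)\le\Psm(\Xi)+\eps_\delta+o(1),\qquad\pi_0\Psm(\Xi)\le\P(\Xi\cap\mathcal U)+o(1)\le\tfrac12\pi_0\P(\Xi)+o(1).
\]
So $\P(\Xi)\le2\eps_\delta+o(1)$. By the FKG inequality,
\[
\P(\mathcal F)\le\P(\Xi)+2\pi_0^{-1}\P(\mathcal F\cap\mathcal U)\le2\eps_\delta+o(1).
\]
If a path of level above $j$ crosses the segment, its higher border realizes $\mathcal F$. If $I$ is vacant, then $j=H_0-\mathfrak a_t(x_2)$ whp. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pCorner}]
We combine a symmetry with the FKG inequality, as in Zhang's argument for planar percolation. Fix intervals $I_0,I_1$ in column $0$. It suffices to work on the event $\cV$ that $I_0$ lies in gap $0$ and $I_1$ lies in gap $i$. This event is measurable with respect to the limits in Proposition \ref{pLin} at time $0$. So there are events $\cV_n$, determined by $h(0,\cdot)$, with $\P(\cV\triangle\cV_n)\to0$.

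Let $j$ be the integer nearest to $\bar h_0(I_0)$, so that $j=H_0$ whp on $\cV$. Fix a face $o$ in $I_0$. Consider $*$-paths in $\{h<j\}$ from $I_1$ to the upper right corner which avoid $o$. Along such a $*$-path the argument around $o$ changes by an odd multiple of $\pi$. Let $\mathcal W^+$ be the event that there is one with a positive change, and $\mathcal W^-$ the event that there is one with a negative change. Given $h(0,\cdot)$, these events are decreasing, and the reflection in the diagonal exchanges them. The FKG and Cauchy--Schwarz inequalities give
\[
\P(\mathcal W^\pm\cap\cV_n)^2\le\P(\mathcal W^+\cap\mathcal W^-\cap\cV_n).
\]

Whp on $\cV$, there is a fence of height $j-i$ close around $I_1$, and a fence of height $j$ around $I_0$ whose sea reaches the boundary. Suppose that both events occur. Join the two $*$-paths along the first fence. This gives a closed $*$-path in $\{h<j\}$ which winds around $o$. It avoids the second fence, so it separates that fence from the boundary, which is impossible. Hence $\P(\mathcal W^\pm\cap\cV)\to0$.

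Whp on $\cV$, the sea $Z_i$ contains a face of $I_1$, since it contains a fence close around a smaller interval. A $*$-path in $\{h<H_0\}$ from $Z_i$ to the corner cannot reach $o$, because of the fence around $I_0$. It would therefore produce $\mathcal W^+$ or $\mathcal W^-$.
\end{proof}

\section{The height function at the centre}\label{sCentre}
\begin{proof}[Proof of Proposition \ref{pCentre}]
Following the strategy of \cite{JM}, we compute a mean and a variance. As $a\to0$, we have $P=\mathsf e+O(a)$ on $\frac12\le|z|\le2$. So the commutator of $P$ with the indicator of any interval of sites has Hilbert--Schmidt norm $O(a)$. Under $\Psm$, every height difference in a column therefore has mean zero and variance $O(a^2)$. Apply \eqref{indep} to $S=\{0\}\times[D,\infty)$, use Proposition \ref{pLevel}(1), and let $D\to\infty$. This shows that $h(0,-1)=H_0$ whp.

By \eqref{gen}, the sites of column $0$ with $\mathsf n=1$ form a determinantal process. Its kernel is the orthogonal projection $\cK_0=M^m\chi M^{-m}$, which acts as the identity on $x<-2m$. Let $Y$ be the number of sites with $-2m\le x<0$ and $\mathsf n=0$. By \eqref{incr}, $h(0,-1)=2m-Y+(1-\mathsf n_{0,-1,1})$. The last term vanishes whp, by \eqref{split} and Lemma \ref{lAs}. Moreover,
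\[
\E Y=\|\chi(\alpha_0+\gamma_0)\bar\chi\|_2^2,\qquad\operatorname{Var}Y=\|\chi\cK_0\bar\chi\|_2^2 .
\]
Lemma \ref{lAs}(b),(d) give $\|\bar\chi\alpha_0\chi\|_2\to0$ and $\|\chi\gamma_0\bar\chi\|_2\le Ce^{-m/C}$. Since $\tr\Pi\,d\Pi=0$ and $w$ winds once around the unit circle,
\[
\|\chi\alpha_0\bar\chi\|_2^2-\|\bar\chi\alpha_0\chi\|_2^2=\frac1{2\pi i}\oint\tr\alpha_0^*\,d\alpha_0=m .
\]
So $\E Y=m+o(1)$. Now insert \eqref{split} into the variance. By the two bounds above, the terms $\alpha_0\chi\alpha_0^*$ and $\gamma_0\bar\chi\gamma_0^*$ contribute $o(1)$ to $\|\chi\cK_0\bar\chi\|_2$. Each of the other three terms contributes at most $\|[P,\chi]\|_2=O(a)$. Hence $Y=m$ whp, and $H_0=m$ whp.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bain} E. Bain, \emph{Local correlation functions of the two-periodic weighted Aztec diamond in mesoscopic limit}, arXiv:2204.06378.
\bibitem{BCJ1} V. Beffara, S. Chhita, K. Johansson, \emph{Airy point process at the liquid-gas boundary}, Ann. Probab. 46 (2018).
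\bibitem{BCJ2} V. Beffara, S. Chhita, K. Johansson, \emph{Local geometry of the rough-smooth interface in the two-periodic Aztec diamond}, Ann. Appl. Probab. 32 (2022).
\bibitem{BD} V. Beffara, H. Duminil-Copin, \emph{Smirnov's fermionic observable away from criticality}, Ann. Probab. 40 (2012).
\bibitem{BN} T. Berggren, M. Nicoletti, \emph{Gaussian free field and discrete Gaussians in periodic dimer models}, arXiv:2502.07241.
\bibitem{BdT} C. Boutillier, B. de Tili\`ere, \emph{Height representation of XOR-Ising loops via bipartite dimers}, Electron. J. Probab. 19 (2014).
\bibitem{CDF} S. Chhita, D. Dauvergne, T. Finn, \emph{The Airy line ensemble at the rough-smooth boundary}, arXiv:2602.24063.
\bibitem{CJ} S. Chhita, K. Johansson, \emph{Domino statistics of the two-periodic Aztec diamond}, Adv. Math. 294 (2016).
\bibitem{CY} S. Chhita, B. Young, \emph{Coupling functions for domino tilings of Aztec diamonds}, Adv. Math. 259 (2014).
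\bibitem{CH} I. Corwin, A. Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. 195 (2014).
\bibitem{Dub} J. Dub\'edat, \emph{Exact bosonization of the Ising model}, arXiv:1112.4399.
\bibitem{DK} M. Duits, A. Kuijlaars, \emph{The two-periodic Aztec diamond and matrix valued orthogonal polynomials}, J. Eur. Math. Soc. 23 (2021).
\bibitem{DHN} H. Duminil-Copin, C. Hongler, P. Nolin, \emph{Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model}, Comm. Pure Appl. Math. 64 (2011).
\bibitem{DL} H. Duminil-Copin, M. Lis, \emph{On the double random current nesting field}, Probab. Theory Related Fields 175 (2019).
\bibitem{DLQ} H. Duminil-Copin, M. Lis, W. Qian, \emph{Conformal invariance of double random currents II: tightness and properties in the discrete}, arXiv:2107.12880.
\bibitem{DM} H. Duminil-Copin, I. Manolescu, \emph{Planar random-cluster model: scaling relations}, Forum Math. Pi 10 (2022); numbering as in arXiv:2011.15090.
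\bibitem{EKLP} N. Elkies, G. Kuperberg, M. Larsen, J. Propp, \emph{Alternating-sign matrices and domino tilings I, II}, J. Algebraic Combin. 1 (1992).
\bibitem{FKG} C. Fortuin, P. Kasteleyn, J. Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. 22 (1971).
\bibitem{GJ} G. Grimmett, S. Janson, \emph{Random even graphs}, Electron. J. Combin. 16 (2009).
\bibitem{JM} K. Johansson, S. Mason, \emph{Airy process at a thin rough region between frozen and smooth}, arXiv:2302.04663.
\bibitem{Kl} F. R. Klausen, \emph{On monotonicity and couplings of random currents and the loop-$\mathrm O(1)$-model}, arXiv:2006.15897.
\bibitem{Lis} M. Lis, \emph{Phase transition free regions in the Ising model via the Kac--Ward operator}, Comm. Math. Phys. 331 (2014).
\bibitem{PS} M. Pr\"ahofer, H. Spohn, \emph{Scale invariance of the PNG droplet and the Airy process}, J. Stat. Phys. 108 (2002).
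\bibitem{SS} E. Seiler, B. Simon, \emph{An inequality among determinants}, Proc. Nat. Acad. Sci. USA 72 (1975).
\end{thebibliography}
\end{document}
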